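\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\Irr}{{\operatorname{Irr}}}
\newcommand{\IBr}{{\operatorname{IBr}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\let\la=\lambda
\let\eps=\varepsilon

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newtheorem{thmB}{Theorem}
\newtheorem{corB}[thmB]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Gauss sums and simple modules in a block]
{Gauss sums and the number of simple modules\\
 in a block of a $p$-solvable group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Malle and Robinson showed that a $p$-block of a finite $p$-solvable group has
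fewer than $p^r$ simple modules if its defect groups have sectional rank
$r\ge1$. Their argument rests on the $k(GV)$-theorem, and hence on the
classification of finite simple groups. We give a short proof which needs
neither. It uses a single class function, whose values are products of Gauss
sums. The same function also yields the $k(GV)$-theorem.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

Brauer asked whether the number $k(B)$ of ordinary irreducible characters in a
$p$-block $B$ of a finite group is bounded by the order of a defect group $D$.
In \cite{MR}, Malle and Robinson put forward a modular counterpart. Write
$\ell(B)$ for the number of irreducible Brauer characters in $B$, and
$p^{s(B)}$ for the largest order of an elementary Abelian section of $D$. They
conjectured that $\ell(B)\le p^{s(B)}$, and established the following
\cite[Thm.~2]{MR}:

\begin{thmB}[Malle--Robinson]   \label{thm:main}
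 If $G$ is a finite $p$-solvable group, then every $p$-block $B$ of $G$ of
 positive defect satisfies $\ell(B)<p^{s(B)}$.
\end{thmB}

The heart of this result is the inequality $k(H)<|V|$ for the class number of
a $p'$-group $H$ acting faithfully on an elementary Abelian $p$-group $V\ne1$.
In \cite{MR} it is deduced from the $k(GV)$-theorem, which asserts that
$k(HV)\le|V|$. The proof of that theorem was completed by Gluck, Magaard, Riese
and Schmid \cite{GMRS}. It is the subject of the book \cite{Sch}, and it
depends on the classification of finite simple groups. We know of no earlier
proof of Theorem~\ref{thm:main} which avoids it.

Our purpose is to prove Theorem~\ref{thm:main} from textbook results alone.
Let $R$ be the ring of algebraic integers in the union of all cyclotomic
fields, and let $\zeta=\exp(2\pi i/p)$. By an \emph{$R$-character} of a finite
group we mean an $R$-linear combination of its irreducible characters. The
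$R$-characters form a ring. The new ingredient is:

\begin{thmB}   \label{thm:psi}
 Let $H$ be a finite $p'$-group and $V$ a non-zero finite $\FF_pH$-module. Then
 there is an $R$-character $\psi$ of $H$ such that
 \begin{enumerate}
  \item[\rm(a)] $\psi(1)=1$;
  \item[\rm(b)] $\psi(h)\in(1-\zeta)R$ if $h\in H$ acts non-trivially on $V$;
   and
  \item[\rm(c)] $|\psi(h)|^2=|V:C_V(h)|$ for all $h\in H$.
 \end{enumerate}
\end{thmB}

For faithful $V$, parts (a) and (b) force every irreducible character to occur
in $\psi$, while (c) shows that $[\psi,\psi]<|V|$. This gives
Theorem~\ref{thm:main}, as we explain in Section~\ref{sec:psolv}.
Theorem~\ref{thm:psi} is proved in Section~\ref{sec:gauss} by a computation
with $n\times n$ matrices, where $n=\dim V$. The argument is the same for all
$p$, $H$ and $V$. In Section~\ref{sec:brauer} a few more lines give a
classification-free proof of the $k(GV)$-theorem itself:

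\begin{corB}   \label{cor:kGV}
 If $V$ is a faithful finite $\FF_pH$-module for a finite $p'$-group $H$, then
 $k(HV)\le|V|$.
\end{corB}

Several of the ideas go back to earlier work. The function
$\delta(h)=|V:C_V(h)|$, and its use together with congruences modulo $p$ to
count characters, are due to Kn\"orr \cite{Kn}. Closest to our approach are the
papers of Gow \cite{Gow} and of Robinson and Thompson \cite{RT}, where square
roots of $\delta$ are exploited under self-duality hypotheses. What we add is a
factorisation $\delta=\psi\overline\psi$ for every module. The products of
Gauss sums which we use occur in Kondo's work \cite{Ko} on $\GL_n(q)$, and the
Euler product in Section~\ref{sec:gauss} is modelled on Weil's proof \cite{We}
of the Hasse--Davenport relation. Related integrality results, which we do not
need, arise for endomorphism rings of Gelfand--Graev representations, see
\cite{He,LS}. The passage from blocks to linear groups is standard, and follows
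the outline in \cite{MR}. The results of \cite{MR} on nearly simple groups are
not considered here.

\section{Proof of the bound for $p$-solvable groups}   \label{sec:psolv}

We need the following classical facts. Let $G$ be a finite $p$-solvable group,
$B$ a $p$-block of $G$, and $\theta$ an irreducible character of $N=O_{p'}(G)$
covered by $B$.
\begin{enumerate}
 \item[(i)] The inertia group $G_\theta$ has a block $b$ with
  $\ell(b)=\ell(B)$ whose defect groups are defect groups of $B$
  (Fong--Reynolds, \cite[Thm.~9.14]{Na}).
 \item[(ii)] If $G_\theta=G$, then the defect groups of $B$ are the Sylow
  $p$-subgroups of $G$ (Fong, \cite[Thm.~10.20]{Na}).
 \item[(iii)] The group $G$ has a Hall $p'$-subgroup, and this meets every
  $p$-regular class. If $N=1$ then $C_G(O_p(G))\le O_p(G)$ (Hall--Higman).
  See \cite[\S6.3]{Gor}.
 \item[(iv)] A $p'$-group acting faithfully on a finite $p$-group $U$ acts
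  faithfully on $U/\Phi(U)$ (Burnside, \cite[Thm.~5.1.4]{Gor}).
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$ and $\theta$ be as above. By (i) and induction on $|G|$ we may assume
that $\theta$ is $G$-invariant. By (ii), the Sylow $p$-subgroups of $X=G/N$ are
then isomorphic to the defect groups of $B$. In particular $X\ne1$.

We first bound $\ell(B)$ by the number $l$ of $p$-regular classes of $X$, using
an argument of Gallagher \cite{Ga}. Let $g_1N,\ldots,g_lN$ represent these
classes. Then $M_i=\langle N,g_i\rangle$ is a $p'$-group and $M_i/N$ is cyclic.
So $\theta$ extends to some $\theta_i\in\Irr(M_i)$, and each irreducible
character of $M_i$ above $\theta$ is the product of $\theta_i$ with a linear
character of $M_i/N$ \cite[Cor.~11.22 and~6.17]{Is}. The restriction to $M_i$
of any $\varphi\in\IBr(B)$ is a sum of such characters. Hence $\varphi$ is a
scalar multiple of $\theta_i$ on the coset $g_iN$. Every $p$-regular element of
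$G$ is conjugate into one of these cosets, so $\IBr(B)$ spans a space of
dimension at most $l$. As $\IBr(B)$ is linearly independent, $\ell(B)\le l$.

Now let $H$ be a Hall $p'$-subgroup of $X$, and put $U=O_p(X)$ and
$V=U/\Phi(U)$. Since $O_{p'}(X)=1$, it follows from (iii) and (iv) that
$l\le k(H)$, that $V\ne1$, and that $H$ acts faithfully on $V$. Moreover $V$ is
an elementary Abelian section of a Sylow $p$-subgroup of $X$. Thus
Lemma~\ref{lem:kH} below gives
\[ \ell(B)\le k(H)<|V|\le p^{s(B)}. \qedhere \]
\end{proof}

\begin{lem}   \label{lem:kH}
 Let $H$ be a finite $p'$-group and $V$ a non-zero faithful finite
 $\FF_pH$-module. Then
 $$k(H)\le\frac1{|H|}\sum_{h\in H}|V:C_V(h)|<|V|.$$
\end{lem}

\begin{proof}
Take $\psi$ as in Theorem~\ref{thm:psi}. For $\mu\in\Irr(H)$, parts (a) and~(b)
give
$$|H|\,[\psi,\mu]=\sum_{h\in H}\psi(h)\overline{\mu(h)}\equiv\mu(1)
  \pmod{(1-\zeta)R}.$$
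Here $\mu(1)$ divides $|H|$, whereas $(1-\zeta)R\cap\ZZ=p\ZZ$. So the $k(H)$
elements $[\psi,\mu]$ of $R$ are all non-zero. By (c),
$$\sum_{\mu\in\Irr(H)}|[\psi,\mu]|^2=[\psi,\psi]
  =\frac1{|H|}\sum_{h\in H}|V:C_V(h)|.$$
This number is rational, so Lemma~\ref{lem:AMGM} yields the first inequality.
The second holds because each index is at most $|V|$, and the one for $h=1$
equals~$1$.
\end{proof}

We have used a familiar argument of Burnside, in the following form:

\begin{lem}   \label{lem:AMGM}
 If $c_1,\ldots,c_m\in R$ are non-zero and $S=\sum_i|c_i|^2$ is rational, then
 $m\le S$.
\end{lem}

\begin{proof}
Let $\Gamma$ be the Galois group over $\QQ$ of a cyclotomic field containing
all $c_i$. Its elements fix $S$ and commute with complex conjugation. By the
inequality of the arithmetic and geometric means,
$$S=\sum_{i=1}^m\frac1{|\Gamma|}\sum_{\sigma\in\Gamma}|\sigma(c_i)|^2
  \ge\sum_{i=1}^m\Big|\prod_{\sigma\in\Gamma}\sigma(c_i)\Big|^{2/|\Gamma|}
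  \ge m,$$
since each of the products is a non-zero rational integer.
\end{proof}

\section{Gauss sums}   \label{sec:gauss}

Let $H$ and $V$ be as in Theorem~\ref{thm:psi}, and set $n=\dim V$.

\subsection{The class function}
Fix a generator $\omega$ of the multiplicative group of the field $K$ with
$p^{n!}$ elements. For $1\le e\le n$, the element
$\omega_e=\omega^{(|K|-1)/(p^e-1)}$ generates $\FF_{p^e}^\times$. If $d$
divides $e$, then $\omega_d=\omega_e^{(p^e-1)/(p^d-1)}$ is the norm of
$\omega_e$. For $t\in\FF_{p^e}$ write $\eps_e(t)=\zeta^{\Tr(t)}$, where $\Tr$
is the trace from $\FF_{p^e}$ to $\FF_p$. For $\la\in\CC$ with $\la^{p^e-1}=1$
put
$$\gamma_e(\la)=-\sum_{a=0}^{p^e-2}\eps_e(\omega_e^a)\,\la^a\ \in R.$$
This is minus the Gauss sum of the character $\omega_e^a\mapsto\la^a$ of
$\FF_{p^e}^\times$. The following properties are classical, see
\cite[Thms.~5.11, 5.12 and~5.14]{LN}:
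\begin{gather}
 \gamma_e(1)=1,\qquad \gamma_e(\la^p)=\gamma_e(\la),\qquad
   |\gamma_e(\la)|^2=p^e\ \text{ if }\la\ne1;   \label{eq:gauss}\\
 \gamma_e(\la)=\gamma_d(\la)^{e/d}\quad
   \text{ if $d\mid e$ and $\la^{p^d-1}=1$}.   \label{eq:HD}
\end{gather}
The second line is the Hasse--Davenport relation. It applies because
$\omega_e^a\mapsto\la^a$ is the composite of the norm with
$\omega_d^a\mapsto\la^a$.

Given $h\in H$, lift its eigenvalues on $V$ to complex roots of unity, as in
the definition of Brauer characters. Let $\Lambda$ be the set of these lifts,
and $m_\la$ the multiplicity of $\la\in\Lambda$. As $V$ is defined over
$\FF_p$, the map $\la\mapsto\la^p$ permutes $\Lambda$ and preserves
multiplicities. For an orbit $O$ of this map, and any $\la\in O$, set
$$d_O=|O|,\qquad m_O=m_\la,\qquad \gamma_O=\gamma_{d_O}(\la).$$
Note that $\sum_Od_Om_O=n$. We define two class functions on $H$ by
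$$\psi(h)=\prod_O\gamma_O^{\,m_O}\qquad\text{and}\qquad
  J(h)=\prod_O\prod_{j=0}^{m_O-1}\big(-p^{jd_O}\big).$$

\begin{proof}[Proof of Theorem~\ref{thm:psi}]
Each $h\in H$ is semisimple on $V$, so $C_V(h)$ has codimension
$\sum_{O\ne\{1\}}d_Om_O$. Thus (a) and (c) follow from \eqref{eq:gauss}. If $h$
acts non-trivially, then $\Lambda$ contains some $\la\ne1$. Its orbit $O$
satisfies
$$\gamma_O\equiv-\sum_{a=0}^{p^{d_O}-2}\la^a=0\pmod{(1-\zeta)R},$$
which gives (b).

It remains to see that $\psi$ is an $R$-character. By Lemma~\ref{lem:euler}
below, $J$ and $J\psi$ are $R$-characters. The values of $J$ are integers prime
to $|H|$, so there is $r\ge1$ with $J(h)^r\equiv1\pmod{|H|}$ for all $h\in H$.
Now
$$\psi=J^{r-1}\cdot J\psi+(1-J^r)\psi.$$
The first summand is an $R$-character. So is the second: its values lie in
$|H|R$, and hence its inner products with the irreducible characters lie
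in~$R$.
\end{proof}

\subsection{An Euler product}
The preceding proof relied on the following:

\begin{lem}   \label{lem:euler}
 Both $J$ and $J\psi$ are $R$-characters of $H$.
\end{lem}

\begin{proof}
For $h\in H$ let
$$f(x)=\prod_{\la\in\Lambda}(x-\la)^{m_\la}\qquad\text{and}\qquad
  A=\CC[x]/(f).$$
Since $f(x^p)=\prod_\la(x^p-\la^p)^{m_\la}$ is divisible by $f(x)$, for all
$a\ge0$ and $e\ge1$ we have a well-defined linear map
$$Y_{a,e}\colon A\longrightarrow A,\qquad u(x)\longmapsto x^a\,u(x^{p^e}).$$
Its matrix in the basis $1,x,\ldots,x^{n-1}$ is obtained by dividing the
monomials $x^{a+ip^e}$, $0\le i<n$, by the monic polynomial $f$. So each entry
is given by a polynomial over $\ZZ$, independent of $h$, in the coefficients of
$f$. Up to sign, these coefficients are the values at $h$ of the Brauer
characters of the exterior powers of $V$. These are ordinary characters, as
$p\nmid|H|$. Therefore \emph{the matrix entries of $Y_{a,e}$, regarded as
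functions of $h$, are generalised characters of $H$}. It suffices to express
$J(h)$ and $J(h)\psi(h)$ as polynomials over $R$, independent of $h$, in such
entries.

We start by showing that
\begin{equation}   \label{eq:trace}
 \tr Y_{a,e}=\sum_{\substack{\la\in\Lambda\\ \la^{p^e}=\la}}\la^a
   \sum_{j=0}^{m_\la-1}p^{je}.
\end{equation}
Decompose $A$ as the direct sum of the algebras
$A_\la=\CC[x]/((x-\la)^{m_\la})$. As $x-\la$ divides $x^{p^e}-\la^{p^e}$, the
$\la$-component of $Y_{a,e}u$ depends only on the $\la^{p^e}$-component of $u$.
So $A_\la$ contributes to the trace only if $\la^{p^e}=\la$. In that case
$x^{p^e}$ has derivative $p^e$ at $\la$, whence
$$x^a(x^{p^e}-\la)^j\equiv\la^ap^{je}(x-\la)^j\pmod{(x-\la)^{j+1}}.$$
The map induced on $A_\la$ is thus triangular in the basis $(x-\la)^j$,
$0\le j<m_\la$, with diagonal entries $\la^ap^{je}$. This proves
\eqref{eq:trace}.

\medskip
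We now work with formal power series in $T$, and use the identity
$\log\det(1-TY)=-\sum_{k\ge1}\tr(Y^k)T^k/k$. Note that $\la\in O$ satisfies
$\la^{p^e}=\la$ if and only if $d_O\mid e$. Since $Y_{0,1}^e=Y_{0,e}$, formula
\eqref{eq:trace} gives
$$\log\det(1-TY_{0,1})
  =-\sum_{e\ge1}\frac{T^e}{e}\sum_{O:\,d_O\mid e}d_O\sum_{j=0}^{m_O-1}p^{je}
  =\log\prod_O\prod_{j=0}^{m_O-1}\big(1-p^{jd_O}T^{d_O}\big).$$
Exponentiating and comparing the coefficients of $T^n$, we get
$J(h)=\det(-Y_{0,1})$. So $J$ is a generalised character.

\medskip
To deal with $J\psi$, choose one element from each Galois orbit on $K^\times$
of length $d\le n$. Write it as $\omega_d^a$ with $0\le a\le p^d-2$, and let
$\cP$ be the set of the pairs $(d,a)$ so obtained. This set does not depend
on~$h$. Put
$$L(T)=\prod_{(d,a)\in\cP}
  \det\big(1-\eps_d(\omega_d^a)\,T^d\,Y_{a,d}\big)^{-1}.$$
Each determinant has constant term~$1$. So the coefficients of $L(T)$ are
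polynomials over $R$ in the entries of the $Y_{a,d}$, and are $R$-characters as
functions of $h$. We claim that
\begin{equation}   \label{eq:L}
 L(T)\equiv\prod_O\prod_{j=0}^{m_O-1}\big(1-p^{jd_O}\gamma_OT^{d_O}\big)
   \pmod{T^{n+1}}.
\end{equation}
The right hand side has degree $n$ and leading coefficient $J(h)\psi(h)$, so
the lemma will follow.

Let $1\le e\le n$. We compute the coefficient of $T^e$ in $\log L(T)$. Only
pairs $(d,a)\in\cP$ with $d\mid e$ contribute. For such a pair, set
$b=a(p^e-1)/(p^d-1)$. Then
$$\omega_d^a=\omega_e^b,\qquad
  \eps_d(\omega_d^a)^{e/d}=\eps_e(\omega_e^b),\qquad
  Y_{a,d}^{\,e/d}=Y_{b,e},$$
so its contribution is $\frac de\,\eps_e(\omega_e^b)\tr Y_{b,e}$. By
\eqref{eq:trace}, the number $\eps_e(\omega_e^b)\tr Y_{b,e}$ depends only on
$b$ modulo $p^e-1$, and is unchanged when $b$ is replaced by $pb$. That is, it
depends only on the Galois orbit of $\omega_e^b$. This orbit has length $d$,
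and each Galois orbit on $\FF_{p^e}^\times$ arises from exactly one pair. Hence
the coefficient in question equals
\begin{align*}
 \frac1e\sum_{b=0}^{p^e-2}\eps_e(\omega_e^b)\tr Y_{b,e}
  &=-\frac1e\sum_{\substack{\la\in\Lambda\\ \la^{p^e}=\la}}\gamma_e(\la)
     \sum_{j=0}^{m_\la-1}p^{je}\\
  &=-\sum_{O:\,d_O\mid e}\frac{d_O}{e}
     \sum_{j=0}^{m_O-1}\big(p^{jd_O}\gamma_O\big)^{e/d_O},
\end{align*}
where we used first \eqref{eq:trace} and then \eqref{eq:HD}. This is also the
coefficient of $T^e$ in the logarithm of the right hand side of \eqref{eq:L},
and the claim is proved.
\end{proof}

\begin{rem}
For $H=C_7\rtimes C_3\le\GL_3(2)$, the function $\psi$ takes the value $1$ at
the identity, $1\pm\sqrt{-7}$ on the two classes of elements of order~$7$, and
$-2$ on the elements of order~$3$. So $[\psi,\psi]=(1+6\cdot8+14\cdot4)/21=5$,
which equals $k(H)$. Equality in the first inequality of Lemma~\ref{lem:kH}
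also holds for $H=\FF_{p^n}^\times$ acting on $V=\FF_{p^n}$, where
$k(H)=|V|-1$.
\end{rem}

\section{Consequences for Brauer's problem}   \label{sec:brauer}

With Theorem~\ref{thm:psi} available, Kn\"orr's method \cite{Kn} applies to the
whole group $H$, and there is no need to look for vectors with special
stabilisers.

\begin{proof}[Proof of Corollary~\ref{cor:kGV}]
We may assume that $V\ne0$. Take $\psi$ as in Theorem~\ref{thm:psi}, and let
$\chi\in\Irr(HV)$ and $\mu\in\Irr(H)$. Then $[\psi\chi_H,\mu]\in R$, and
$$|H|\,[\psi\chi_H,\mu]\equiv\chi(1)\mu(1)\pmod{(1-\zeta)R}.$$
By It\^o's theorem \cite[Thm.~6.15]{Is}, $\chi(1)$ divides the index $|H|$ of
the Abelian normal subgroup $V$. So $\chi(1)\mu(1)$ is prime to $p$, and the
$k(HV)k(H)$ numbers $[\psi\chi_H,\mu]$ are all non-zero. By the second
orthogonality relation and the equality $|C_{HV}(h)|=|C_H(h)|\,|C_V(h)|$, we
have
$$\sum_{\chi,\mu}|[\psi\chi_H,\mu]|^2
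  =\frac1{|H|}\sum_{h\in H}|V:C_V(h)|\,|C_{HV}(h)|
  =\frac{|V|}{|H|}\sum_{h\in H}|C_H(h)|=|V|\,k(H).$$
Now Lemma~\ref{lem:AMGM} gives $k(HV)k(H)\le|V|\,k(H)$.
\end{proof}

\begin{rem}
Nagao \cite{Nag} reduced Brauer's inequality $k(B)\le|D|$ for blocks of
$p$-solvable groups to the statement of Corollary~\ref{cor:kGV}. So this
inequality, too, is independent of the classification of finite simple groups.
\end{rem}

\end{document}
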